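# The geometric Bombieri–Lang conjecture in the presence of a big local system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective variety of general type over the function field of a complex curve. Suppose that one fibre of a model of $X$ carries a big complex local system. We prove that, outside a proper closed subset, the height of an algebraic point of $X$ is bounded linearly by its discriminant. This gives the geometric Bombieri–Lang conjecture for $X$. If the local system is large, we also obtain the precise form of the conjecture due to Xie and Yuan.

## 1. Results

Let $K=\mathbb C(B)$ be the function field of a smooth complex curve, and let $X$ be a geometrically integral projective variety over $K$. Fix an ample Weil height $h\ge1$ on $X(\bar K)$, and put
$$\gamma(x)=\operatorname{genus}(K(x))/[K(x):K].$$

A *model* of $X$ is a flat projective family $\mathcal X$ over an open subset of $B$, with generic fibre $X$. A *constant model* is a birational $K$-map $T_K\dashrightarrow X$, with $T$ projective over $\mathbb C$. It *induces* the images of the points of $T(\mathbb C)$ at which it is defined. Let $\operatorname{Sp}(X)$ be the Zariski closure of the union of the images of all non-constant rational maps from abelian varieties to $X_{\bar K}$.

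The geometric Bombieri–Lang conjecture has three forms [XY1, Conjecture 1.1], [Xi, §2].

* **(H)** If $X$ is of general type, its $K$-points outside some proper closed subset have bounded height.
* **(G)** If $X$ is of general type and $X(K)$ is Zariski dense, then $X$ has a constant model that induces all $K$-points outside some proper closed subset.
* **(S)** The closure of $(X\setminus\operatorname{Sp}X)(K)$ contains finitely many distinct subvarieties, including its irreducible components, with constant models that together induce all of $(X\setminus\operatorname{Sp}X)(K)$. If $X_{\bar K}$ contains no rational curve, these models can be taken to be the normalisations.

A complex local system on a complex projective scheme is *large* if it has infinite monodromy on the normalisation of every irreducible curve. It is *big* if this holds for all irreducible curves through some point. For normal varieties these are the usual notions (see Lemma 6.1).

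**Theorem A.** *Suppose that $X$ is of general type and that some closed fibre of some model carries a big local system. Then there are a closed subset $Z\subsetneq X$ and a constant $c$ such that*
$$h(x)\le c\,(1+\gamma(x))\qquad\text{for all }x\in(X\setminus Z)(\bar K).\tag{1}$$

**Theorem B.** *Under the hypotheses of Theorem A, (H) and (G) hold. If $X$ is arbitrary and some closed fibre of some model carries a large local system, then (1) holds with $Z=\operatorname{Sp}(X)$, and (S) holds.*

The local system need not be semisimple, and it need not extend to the total space of the model.

### Previous results

The conjecture was known in the following cases; see the July 2026 survey [Xi].

* Curves (Manin, Grauert).
* Varieties with ample cotangent bundle (Noguchi, Martin-Deschamps).
* Constant hyperbolic varieties and hyperbolically embedded families (Noguchi).
* Subvarieties of abelian varieties (Raynaud, Buium, Hrushovski).
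* Varieties finite over an abelian variety. Xie and Yuan [XY1, XY2] treated the hyperbolic and trace-zero cases, and Gao [Ga1] the general case.

Gao [Ga2] has since proved gcd and abc inequalities for rational points of abelian varieties. A proof of Bombieri–Lang over number fields has been announced (see [Tu, §1.4]); it plays no role here.

A variety finite over an abelian variety carries a large local system with abelian monodromy. So Theorem B contains the theorem of Xie–Yuan and Gao over $\mathbb C(B)$. Our results go further in two ways.

1. **The monodromy is arbitrary.** Examples include ramified covers of Kuga fibre varieties over compact Shimura varieties. For these, every finite étale cover can have trivial Albanese variety.
2. **The bound covers all algebraic points, with one constant.** To my knowledge this is new even for ramified covers of non-isotrivial abelian varieties. For constant abelian varieties, compare [Ya3].

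Our constant $c$ is not explicit, and we do not obtain the sharp coefficient in Vojta's conjecture.

### Method

We follow the plan of Brunebarbe's proof of the Green–Griffiths–Lang conjecture for such varieties [Br], which builds on [Zu, Ey, CCE]. The solvable part of the monodromy leads to Albanese maps. Each simple part either comes from an integral variation of Hodge structure or gives an unbounded $p$-adic representation. In the latter case one lifts the curves under study to a ramified cover, where Albanese methods apply.

Two difficulties are specific to our problem. First, the abelian varieties that occur move with the point $x$. We handle this in §3 with differential algebra in the style of Manin and Buium. Second, lifting to a ramified cover increases the genus, and the one-forms that should control this increase exist only along the fibres. This is overcome in §4, the main new step.

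The ultraproduct of §2 is in the spirit of the globally valued fields of Ben Yaacov and Hrushovski. Lemma 2.3 and Case 3 of §4 adapt auxiliary-function arguments of Yamanoi [Ya1, Ya2]. Converting ramification into tangency with the branch divisor is an idea used by Noguchi–Winkelmann–Yamanoi, Corvaja–Zannier and Gao.

**Conventions.** A point counts as a variety of general type. *Maximal Albanese dimension* means admitting a morphism to an abelian variety that is generically finite onto its image. We use the following consequence of Iitaka's easy addition: the general member of a family of subvarieties covering a variety of general type is of general type.

## 2. Limits of points of large height

Fix a non-constant $t\in K$, and let $\delta=d/dt$ act on $\bar K$. For a finite extension $F$ of $\mathbb C(t)$, let $[F]$ be its degree. Let $d(F)$ be the degree of the ramification divisor of $t$, divided by $[F]$.

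By Riemann–Hurwitz, $1+d(K(x))$ and $1+\gamma(x)$ are comparable. We have $d(FF')\le d(F)+d(F')$. If $F\subset F'$, then $d(F')-d(F)$ is the degree of the ramification divisor of $F'/F$, divided by $[F']$.

For $f\in F$ and a set $S$ of places of $F$, put
$$m_S(f)=\frac1{[F]}\sum_{v\in S}\max(0,-\operatorname{ord}_vf).$$
Let $h(f)$ be this sum over all places. Computing in a local parameter gives
$$m_S(\delta f)\le 2m_S(f)+d(F),\qquad m_S(\delta f/f)\le \#S/[F]+d(F).\tag{2}$$

Fix an ultrafilter on a **countable** set $I$, and positive numbers $N_i$ tending to infinity along it. Limits and "almost all $i$" refer to this ultrafilter. Let $\widehat K$ be the ultrapower of $(\bar K,\delta)$. For $f=(f_i)\in\widehat K$, put $\mathbf h(f)=\lim h(f_i)/N_i$.

A *frame* is a family $F=(F_i)$ of finite extensions of $\mathbb C(t)$ in $\bar K$. It is *tame* if $d(F_i)/N_i\to0$. Define fields
$$\mathbf M_F=\{f: f_i\in F_i\text{ for almost all }i,\ \mathbf h(f)<\infty\},\qquad \mathbf k_F=\{f\in\mathbf M_F:\mathbf h(f)=0\}.$$
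Let $\mathbf M$ and $\mathbf k$ be their unions over all tame frames, and let $\mathbf k^+=\{f\in\widehat K:\mathbf h(f)=0\}$. Thus
$$\bar K\subset\mathbf k=\mathbf M\cap\mathbf k^+.$$

By (2), $\mathbf M_F$ and $\mathbf k_F$ are $\delta$-stable when $F$ is tame. A root of a monic polynomial has no worse poles than the coefficients, so $\mathbf k^+$ is algebraically closed. So is $\mathbf k$: adjoining a root of a separable monic polynomial ramifies only at the poles of its coefficients and the zeros of its discriminant.

A *set of places* of a frame is a family $S=(S_i)$ of sets of places of the $F_i$. Put
$$|S|=\lim \frac{\#S_i}{[F_i]N_i}.$$
Call $S$ *negligible* if $|S|=0$. "At almost all places" means outside a negligible set. Define
$$\mathcal O_S=\{f\in\mathbf M_F: m_{S_i}(f_i)/N_i\to0\},$$
$$\mathfrak m_S=\{f\in\mathcal O_S:f\text{ vanishes at almost all places of }S\}.$$
An element of $\mathcal O_S$ is regular at almost all places of $S$.

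**Lemma 2.1.**

(a) *$\mathcal O_S$ is a $\mathbf k_F$-algebra, integrally closed in $\mathbf M_F$, and $\mathfrak m_S$ is an ideal. If $P_1,\dots,P_r$ partition the set of all places, then $\bigcap_j\mathcal O_{P_j}=\mathbf k_F$.*

(b) *If $0\ne s\in\mathbf M_F$ vanishes to order at least $\ell$ at almost all places of $S$, then $\ell|S|\le\mathbf h(s)$.*

(c) *If $F$ is tame, then $\delta\mathcal O_S\subset\mathcal O_S$. If moreover $S$ is negligible, then $\delta^rf/f\in\mathcal O_S$ for all $r$ and all non-zero $f\in\mathbf M_F$.*

(d) *Let $Y$ be a projective variety over a subfield of $\mathbf k_F$, with its function field embedded in $\mathbf M_F$ over that subfield. For every finite affine open cover $(U_j)$ of $Y$, there is a partition $(P_j)$ of the set of all places with $\mathcal O(U_j)\subset\mathcal O_{P_j}$.*

*Proof.* Parts (a) and (b) follow from the definitions, and (c) follows from (2).

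For (d), choose forms $G_1,\dots,G_n$ of equal degree, without a common zero on $Y$, such that each set $\{G_a\ne0\}$ is non-empty and lies in some $U_j$. Assign each place $v$ to an index $a$ minimising $\operatorname{ord}_vG_a$. All $G_b/G_a$ are then regular at $v$. The ring of $\{G_a\neq0\}$ is integral over the algebra generated by these ratios, so (a) applies. ∎

**Lemma 2.2 (Chevalley–Weil).** *Let $Y'\to Y$ be a finite étale morphism of projective varieties over $\mathbf k$. Every lift of a point of $Y(\mathbf M)$ lies in $Y'(\mathbf M)$.*

*Proof.* Replace $Y$ by the closure of the point. Cover it by affine open sets over which $Y'$ is given by a monic polynomial with invertible discriminant. Choose a tame frame over which everything is defined. By Lemma 2.1(d), at almost every place one of these polynomials has regular coefficients and unit discriminant. So the lift generates an extension of bounded degree with negligible ramification. ∎

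**Lemma 2.3.** *Let $F$ be tame, and let $R\subset\mathcal O_S$ be a finitely generated $\delta$-stable $\mathbf k_F$-algebra. If the zero set of $J=R\cap\mathfrak m_S$ is empty or has codimension at least two in $\operatorname{Spec}R$, then $S$ is negligible.*

*Proof.* The case $J=R$ is clear. Otherwise let $e=\dim R$. Fix generators, and let $R_n$ be the span of their monomials of degree at most $n$. For suitable positive constants:

* $\dim R_n\ge c_1n^e$, and the image of $R_n$ in $R/J$ has dimension $O(n^{e-2})$;
* $\delta R_n\subset R_{n+c_2}$;
* $\mathbf h(s)\le c_3n$ for $s\in R_n$.

Let $J_\ell$ be the ideal of all $s$ with $s,\delta s,\dots,\delta^{\ell-1}s\in J$. The map $s\mapsto\delta^\ell s \bmod J$ is $\mathbf k_F$-linear on $J_\ell$. Hence $J_\ell\cap R_n$ has codimension $O(\ell(n+c_2\ell)^{e-2})$ in $R_n$.

Fix $r$ and take $\ell=rn$. For large $n$ there is a non-zero $s\in J_\ell\cap R_n$. At almost all places $dt$ has order zero, so $s$ vanishes to order at least $\ell$ at almost all places of $S$. Thus $r|S|\le c_3$, and $r$ is arbitrary. ∎

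## 3. Maximal Albanese dimension

Let $0\to W\to E\to A\to0$ be the universal vector extension of an abelian variety. In a complex family, its fibres are $H_1(A_b,\mathbb C)/H_1(A_b,\mathbb Z)$. They therefore carry a flat connection, and this connection is algebraic [MM], [BP, Appendix H].

Over $\bar K$ or $\mathbf k$, it gives a derivation $\delta_E$ of $\mathcal O_E$ that extends $\delta$ and is compatible with the group law. A subvariety is *horizontal* if its ideal is $\delta_E$-stable. For a point $w$ with values in a differential extension field, let $\operatorname{dlog}w$ be the tangent vector $\delta\circ w^*-w^*\circ\delta_E$, translated to the origin. The map $\operatorname{dlog}$ is a homomorphism. On $W\subset\operatorname{Lie}E$ it equals the Gauss–Manin connection $\nabla$.

Let $W^\flat$ be the largest $\nabla$-stable subspace of $W$. It is the annihilator of the span of the $\nabla^r(W^\perp)$, for $0\le r\le2\dim A$.

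Over $\bar K$, call a point of $A$ *small* if it is the sum of a torsion point and a complex point of a constant abelian subvariety. Small points have Néron–Tate height zero. They are Zariski dense, and they lift to small points under surjective homomorphisms. We use two classical results.

* **Theorem of the kernel** (Manin, Chai [Ch]; see [BP, Appendix K]). If a local logarithm of a point of $A(\bar K)$ is a combination of periods with constant complex coefficients, then the point is small.
* **Height comparison** [Si, Theorem A]. In a fixed projective family of abelian varieties, the Weil and Néron–Tate heights on the fibre over $\tau$ differ by $O(1+h(\tau))$.

**Lemma 3.1.** *Let $A$ be defined over $\bar K$. Let $Z\subset E$ be an irreducible horizontal subvariety, and let $\bar Z$ be the closure of its image in $A$.*

(a) *Small points are Zariski dense in $\bar Z$.*

(b) *If $\bar Z=A$ and $Z+W^\flat=Z$, then $Z=E$.*

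*Proof.* Let $S$ be the stabiliser of $Z$, and let $H\supset S$ be the connected subgroup generated by $Z-Z$. Let $A'\subset A''$ be the images of $S^0$ and $H$ in $A$.

We first show that $A''/A'$ is constant. This goes back to Buium [Bu]; we use the argument of Pillay and Ziegler [PZ]. Spread out over a curve, and take nearby general points $b,b'$. Parallel transport is an isomorphism of complex Lie groups $(E/S)_b\to(E/S)_{b'}$ that preserves $Z/S$.

To a smooth point $z$ of $Z/S$, attach the $N$-jet at the origin of $(Z/S)-z$. Since $Z/S$ has trivial stabiliser, this morphism to a Grassmannian is injective for large $N$, by Noetherianity. Transport acts linearly on jets. Its graph is therefore algebraic over the smooth locus of $(Z/S)_b$, and hence over the group $(H/S)_b$. So the algebraic groups $(H/S)_b$ are mutually isomorphic. The maximal abelian quotient of $H/S$ is thus constant, and it is isogenous to $A''/A'$.

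(a) The image of $\bar Z$ in $A/A''$ is a single point. It lifts locally to a horizontal analytic section, so it is small by the theorem of the kernel.

By Poincaré reducibility there is a surjection $q:A\to A_0$, with $A_0$ constant, that induces an isogeny $A''/A'\to A_0$. The image $q(\bar Z)$ is horizontal, hence constant. So small points are dense in the image of $\bar Z$ in $A_0\times A/A''$. The kernel of $A\to A_0\times A/A''$ has identity component $A'$, and $\bar Z$ is $A'$-stable. This proves (a).

(b) Now $A''=A$, so $A=A'+A_1$ for a constant abelian subvariety $A_1$. The vector part $W(A_1)$ maps into $W^\flat\subset S$. The homomorphism $E(A')\to E/S$ lands in a vector group. It is zero, because a universal vector extension has no non-zero homomorphism to $\mathbb G_a$. Thus $S\supset W(A')+W(A_1)=W$, and $Z=E$. ∎

**Proposition 3.2.** *Let $Y$ be a projective variety over $\mathbf k$ of maximal Albanese dimension. If some $y\in Y(\mathbf M)$ is generic over $\mathbf k$, then $Y$ has Kodaira dimension zero.*

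*Proof.* By normalisation and Stein factorisation, we may assume that $Y$ is normal, with a finite morphism $\varphi:Y\to A$ to an abelian variety. Put $a=\varphi(y)$, $G=E/W^\flat$ and $W'=W/W^\flat$.

*Step 1: a canonical lift of $a$ to $G$.* Let $\lambda\in(\operatorname{Lie}G)^*$ annihilate $W'$, and let $u\in W'\otimes\mathbf M$. Then $\langle\lambda,u\rangle=0$ and
$$\langle\nabla^{r+1}\lambda,u\rangle=\delta\langle\nabla^r\lambda,u\rangle-\langle\nabla^r\lambda,\nabla u\rangle .$$
As $\lambda$ and $r$ vary, the $\nabla^r\lambda$ span $(\operatorname{Lie}G)^*$. Hence there is a linear differential operator $\Pi:\operatorname{Lie}G\to W'$ over $\mathbf k$ with $\Pi(\nabla u)=u$.

Choose a lift $w_0\in G(\mathbf M)$ of $a$. The point
$$w=w_0-\Pi(\operatorname{dlog}w_0)$$
does not depend on this choice. Over any affine open $U\subset\varphi(Y)$, we can take $w_0$ from a trivialisation $G|_U\simeq U\times W'$. So the coordinates of $w$ and of $\operatorname{dlog}w$ lie in the differential algebra generated by $\mathcal O(U)$.

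Applying Lemma 2.1(a), (c) and (d) to an affine cover shows that $\operatorname{dlog}w$ is defined over $\mathbf k$. Add this invariant vector field to $\delta_G$. We obtain a derivation $\delta'$ of $\mathcal O_G$, defined over $\mathbf k$, such that $\delta(f(w))=(\delta'f)(w)$.

*Step 2: stable subvarieties.* Let $Z\subset G$ be an irreducible $\delta'$-stable subvariety over $\mathbf k$. We claim that the image of $a$ in $A/\operatorname{Stab}(\bar Z)$ is $\mathbf k$-rational.

The translate $Z-w$ is $\delta_G$-stable. Spread out the data over a complex variety, so that they are the fibre over a $\mathbf k$-point $(\tau_i)$. For almost all $i$, Lemma 3.1 applies to the preimage of $Z_i-w_i$ in $E_i$. So small points are dense in $\bar Z_i-a_i$.

Since $h(\tau_i)=o(N_i)$, the height comparison shows that any family of small points defines a $\mathbf k^+$-point. These points are Zariski dense in $\bar Z-a$ over $\widehat K$, so $\bar Z-a$ is defined over $\mathbf k^+$. The same then holds for the coset
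$$a+\operatorname{Stab}(\bar Z)=\{a':\bar Z-a'=\bar Z-a\}.$$
As $\mathbf M\cap\mathbf k^+=\mathbf k$, the claim follows.

Apply the claim to the closure of $w$. Since $a$ is generic in $\varphi(Y)$, the variety $\varphi(Y)$ is a translate of an abelian subvariety. We may therefore start again with $\varphi$ surjective.

Now $a$ is generic in $A$. The claim gives $\bar Z=A$ for every $Z$, and Lemma 3.1(b) gives $Z=G$. Irreducible components of stable subschemes are stable in characteristic zero. Hence $w$ is generic in $G$, and for each affine open $U\subset A$,
$$R=\mathcal O(G|_U)\subset\mathbf M\ \text{ is $\delta$-stable and has no non-zero proper $\delta$-stable ideal.}\tag{3}$$

*Step 3: ramification.* The pull-back of an invariant volume form shows that $\kappa(Y)\ge0$. Suppose $\kappa(Y)>0$. Dividing a suitable pluricanonical form by a power of this volume form gives $f\in\mathbf k(Y)\setminus\mathbf k$ that is regular wherever $\varphi$ is étale.

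Let $D\subset A$ be a reduced divisor containing the image of the non-étale locus. Cover $A$ by affine open sets on which $D$ is principal. Choose a tame frame over which all these data are defined, and apply Lemma 2.1(d).

Let $U$ be one of the open sets, $P$ its set of places, and $g$ an equation of $D$ on $U$. We show that $f\in\mathcal O_P$. By Lemma 2.1(a), this gives the contradiction $f\in\mathbf k$.

Both $R$ and $R'=\mathcal O(\varphi^{-1}U)$ lie in $\mathcal O_P$, the first by Step 1 and the second by integrality. Let $\mathfrak r\subset R'$ be the radical ideal of the non-étale locus. Then $g\in\mathfrak r$, and $f\mathfrak r^m\subset R'$ for some $m$. If $S\subset P$ is the set of poles of $f$, it follows that $\mathfrak r\subset\mathfrak m_S$.

At every codimension-one point of $\operatorname{Spec}R'$ we have $g\in\mathfrak r^2$. So the ideal $J=\{b\in\mathcal O(U):bg\in\mathfrak r^2\}$ has a zero set of codimension at least two. For $b\in J$, the Leibniz rule gives $\delta(bg)\in\mathfrak m_S$, and hence $b\,\delta g\in\mathfrak m_S$. Thus $R\cap\mathfrak m_S$ contains $g$ and $J\,\delta g$.

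The function $g$ is a reduced equation on $G|_U$. By (3), $\delta g$ vanishes on no component of $\{g=0\}$. So Lemma 2.3 applies, and $S$ is negligible.

Finally, (3) gives an identity $1=\sum_r c_r\delta^rg$ with $c_r\in R$. By Lemma 2.1(c),
$$1/g=\sum_r c_r\,\delta^rg/g\in\mathcal O_S.$$
Therefore $f\in R'[1/g]\subset\mathcal O_S$. Since $f$ has no poles in $P\setminus S$, we get $f\in\mathcal O_P$. ∎

**Corollary 3.3.** *Let $Y$ be a projective variety over $\bar K$, of general type and maximal Albanese dimension. Every $y\in Y(\mathbf M)$ that is generic over $\bar K$ lies in $Y(\mathbf k)$.*

*Proof.* The closure of $y$ over $\mathbf k$ is the generic member of a covering family of $Y$. So it is of general type and of maximal Albanese dimension. By Proposition 3.2 it is a point. ∎

## 4. Lifting points to spectral covers

A *spectral cover* of a smooth projective variety $X_0$ consists of:

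* a smooth connected projective variety $\Sigma$ with a faithful action of a finite group $\Gamma$;
* an invariant morphism $\pi:\Sigma\to X_0$ such that $\Sigma/\Gamma\to X_0$ is birational;
* for each $g\ne1$ in $\Gamma$, a non-zero section $\eta_g$ of $\pi^*\Omega_{X_0}$ that vanishes at every fixed point of $g$.

Each $\eta_g$ also defines a holomorphic one-form on $\Sigma$. Over $\mathbb C$, we say that the cover has *rational periods* if every class $[\operatorname{Re}\eta_g]$ lies in $H^1(\Sigma,\mathbb Q)$.

**Proposition 4.1.** *Let $\mathcal X\to B$ be a smooth model of $X$, and let $Q\to B$ be a morphism of complex varieties. Let $\pi:\Sigma\to\mathcal X\times_BQ$ be a family of spectral covers, smooth and projective over $Q$. Assume that the points $q$ for which $\Sigma_q$ has rational periods have uncountable image in $B$.*

*Let $x\in X(\mathbf M)$ be generic over $\bar K$. Then there is a $B$-morphism $\beta:\operatorname{Spec}\bar K\to Q$ such that all lifts of $x$ to $\Sigma_\beta$ lie in $\Sigma_\beta(\mathbf M)$.*

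*Proof.* Shrink $B$ so that $t:B\to\mathbb A^1$ is étale. Replace $Q$ by a minimal closed subset satisfying the uncountability hypothesis. Then $Q$ is irreducible, and the hypothesis survives shrinking $Q$ and taking finite étale covers.

We may thus assume that $Q$ is smooth and affine, and that each connected component $R$ of each fixed locus $\Sigma^g$, $g\ne1$, is smooth over $Q$ with connected fibres. We regard $R$ as labelled by $g$, and write $\eta_R=\eta_g$.

**Step 1: two types of components.** Consider the exact sequence
$$0\to\mathcal O_\Sigma\,dt\to\pi^*\Omega_{\mathcal X}\to\pi^*\Omega_{\mathcal X/B}\to0 .$$
The obstruction to lifting $\eta_R$ is a section of the vector bundle on $Q$ with fibres $H^1(\Sigma_q,\mathcal O)$. After shrinking $Q$, it is either nowhere zero (*type I*) or identically zero (*type II*).

In type II, choose a lift $\tilde\eta_R$. Its restriction to $R$ is $c\,dt$ for a function $c$ on $Q$. Subtracting $c\,dt$, we may assume that $\tilde\eta_R$ vanishes on $R$.

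**Step 2: a vector field along which the periods are constant.** Let $R$ be of type II. Regard $\tilde\eta_R$ as a one-form on the total space $\Sigma$. The Gauss–Manin derivative $\nabla_\xi[\eta_R]$ is represented by the contraction of $d\tilde\eta_R$ with a lift of $\xi$. This is a *holomorphic* one-form on the fibre. Its class therefore vanishes if and only if its real part does.

Let $\mathcal K\subset TQ$ be the common kernel of the maps $\xi\mapsto\nabla_\xi[\eta_R]$, for $R$ of type II. After shrinking, it is a subbundle. On a ball in $Q$, the real-analytic map
$$q\longmapsto\big([\operatorname{Re}\eta_{R,q}]\big)_{R\text{ of type II}}$$
has a differential with kernel exactly $\mathcal K$. Its level sets are thus submanifolds tangent to $\mathcal K$.

If $dt$ vanished on $\mathcal K$, then $t$ would take only countably many values on each level set. It would then take only countably many values at the points with rational periods, contrary to the hypothesis.

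So, after shrinking, $\mathcal K$ has an algebraic section $\xi$ with $\xi(t)=1$. Over every local integral curve of $\xi$, the forms $\tilde\eta_R$ are closed.

Choose a minimal non-empty Zariski closed $\xi$-invariant subset $Q_0\subset Q$. Components and singular loci of invariant sets are invariant, so $Q_0$ is irreducible and smooth. It is smooth over $B$, since $\xi(t)=1$.

**Step 3: the choice of $\beta$.** Write $x=(x_i)$. Regard $x_i$ as a morphism $C_i\to\mathcal X$, where $C_i$ is the locus étale over $B$ in the curve with function field $K(x_i)$.

Let $H_i$ be the union of those components of $C_i\times_BQ_0$ over which $\pi$ pulls back generically to a $\Gamma$-torsor. Extend this torsor to a finite normal cover $\tilde H_i\to H_i$. There is an equivariant rational map $\mu_i:\tilde H_i\dashrightarrow\Sigma$.

The field $\xi$ lifts to $H_i$, which is étale over $Q_0$. By the minimality of $Q_0$, no divisor of $H_i$ is invariant. So there is a closed set $\Theta_i\subset Q_0$ of codimension at least two, over whose complement:

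* $\mu_i$ is a morphism;
* the branch locus of $\tilde H_i\to H_i$ is empty or a smooth divisor transverse to $\xi$.

For $R$ of type II, $\mu_i^*\tilde\eta_R$ is a function times $dt$, since it comes from $\Omega_{C_i}$. Choose a closed set $\Theta_i'\subsetneq Q_0$ containing the images of the zeros of these functions, on all components where they are not identically zero.

Since $I$ is countable, there is a smooth irreducible curve $B'\subset Q_0$ that dominates $B$, misses every $\Theta_i$, and lies in no $\Theta_i'$. For instance, take a very general complete intersection. Embed $K'=\mathbb C(B')$ in $\bar K$ over $K$. This defines $\beta$, and we regard $\Sigma_\beta$ as a variety over $K'$.

**Step 4: the ramified places.** Lift $x$ to $x'\in\Sigma_\beta(\widehat K)$. Put $F_i=K'(x_i)$ and $F_i'=K'(x_i')$. The frame $F$ is tame, and $F_i'/F_i$ is Galois with group contained in $\Gamma$ for almost all $i$. Also $x'\in\Sigma_\beta(\mathbf M_{F'})$. It suffices to show that the places of $F'$ ramified over $F$ form a negligible set.

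Discard the places that do not lie over both a point of $B'$ and a point of $C_i$; they form a negligible set. Each remaining place $v$ gives a germ of a curve in $\tilde H_i$, with centre $p_v$. If $v$ is ramified, a generator $g$ of its inertia group fixes $p_v$. So $\mu_i(p_v)$ lies in a component $R$ of $\Sigma^g$.

Fix the labelled component $R$, and let $S$ be the set of ramified places obtained in this way. We must prove that $|S|=0$.

Cover $\Sigma_\beta$ by finitely many affine open sets $U_j$, each mapping into an affine open set of $X_{K'}$. Let $(P_j)$ be the partition of Lemma 2.1(d). Let $\mathcal I$ be the ideal sheaf of $R_\beta$. Since $x'$ reduces into $R$ at the places of $S$, we have $\mathcal I(U_j)\subset\mathfrak m_{S\cap P_j}$.

On $U_j$, lift $\eta_R$ to a section $\sum_r a_r\,du_r$ of $\mathcal I\cdot\pi^*\Omega_{\mathcal X}$. Here $a_r\in\mathcal I(U_j)$, and the $u_r$ are functions pulled back from $X_{K'}$. In type II, use the lift $\tilde\eta_R$. Evaluating on $x'$ gives $z_j\,dt$, where
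$$z_j=\sum_ra_r\,\delta u_r\in\mathbf M_{F'}.$$

Since $[F_i':F_i]$ is bounded, $\mathcal O_{P_j}\cap\mathbf M_F$ is the ring attached to the places of $F$ below $P_j$. It is $\delta$-stable, because $F$ is tame. It contains the $u_r$, and therefore
$$z_j\in\mathcal O_{P_j}\cap\mathfrak m_{S\cap P_j}.\tag{4}$$
The differences $z_j-z_l\in\mathcal I(U_j\cap U_l)$ form a cocycle representing the obstruction of Step 1.

**Case 1: $R$ is of type I.** The rings $\mathcal O(U_j)[z_j]\subset\mathbf M_{F'}$ glue to a quasi-coherent algebra $\mathcal A$ on $\Sigma_\beta$. Let $\mathcal A_m$ be the subsheaf generated by $1,z_j,\dots,z_j^m$. Then $\mathcal A_m/\mathcal A_{m-1}\simeq\mathcal O/\mathcal I_m$ for an increasing sequence of ideals $\mathcal I_m$. This sequence stabilises at some ideal $\mathcal I_\infty$.

Suppose $\mathcal I_\infty=\mathcal O$. Then each $z_j$ is integral over $\mathcal O(U_j)$. The normalised traces of the $z_j$ down to $K'(\Sigma_\beta)$ are regular on the $U_j$ and split the cocycle. This contradicts type I, so $\mathcal I_\infty\neq\mathcal O$.

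Only finitely many sheaves $\mathcal O/\mathcal I_m$ occur, and all are non-zero. So there is one ample divisor $D$ such that every $(\mathcal O/\mathcal I_m)(D)$ has $H^1=0$ and $H^0\ne0$. It follows that $H^0(\mathcal A(D))$ is **infinite-dimensional**.

Let $\mathcal J\subset\mathcal A$ be the ideal generated locally by $\mathcal I$ and $z_j$. For each $\ell$, the sheaf $\mathcal A/\mathcal J^\ell$ is coherent on the projective variety $\Sigma_\beta$. Hence there is a non-zero element
$$s\in H^0(\mathcal J^\ell(D))\subset\mathbf M_{F'}.$$

Fix non-zero $\sigma_j\in\mathcal O(U_j)$ that clear the denominators of $\mathcal O(D)$ on $U_j$, and put $c=\sum_j\mathbf h(\sigma_j)$. By (4), $\sigma_js$ lies in $\mathcal O_{P_j}$ and in $\mathfrak m_{S\cap P_j}^\ell$. The first fact gives $\mathbf h(s)\le c$. The second gives
$$\ell\,|S\cap P_j|\le\mathbf h(\sigma_js)\le2c .$$
Since $c$ does not depend on $\ell$, we get $|S|=0$.

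**Case 2: $R$ is of type II, and the common value $z$ of the $z_j$ is non-zero.** By (4), $\mathbf h(z)=0$ and $z$ vanishes at almost all places of $S$. So $|S|=0$.

**Case 3: $R$ is of type II and $z=0$.** By the choice of $B'$, for almost all $i$ the form $\mu_i^*\tilde\eta_R$ vanishes on the whole component of $\tilde H_i$ containing $x_i'$.

Let $v\in S_i$. Near $\mu_i(p_v)$, let $\Phi$ be the holomorphic fibrewise primitive of $\eta_R$ that vanishes on $R$. We claim that
$$\Phi\text{ vanishes identically on the germ of $x_i'$ at }v.\tag{5}$$

By Step 3, the cover $\tilde H_i\to H_i$ has the form $(y,u)\mapsto(y^e,u)$ near $p_v$, with $\xi$ equal to the first coordinate field on $H_i$. The element $g$ fixes $\{y=0\}$ pointwise. So this divisor maps into $R$, and $\Phi\circ\mu_i$ vanishes on it.

Each curve $u=\text{const}$ lies over an integral curve of $\xi$. Over that integral curve, $\tilde\eta_R$ is closed and vanishes on $R$, so it equals $d\Phi$. Since $\mu_i^*\tilde\eta_R=0$, the function $\Phi\circ\mu_i$ does not depend on $y$. It is therefore zero, which proves (5).

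Let $A$ be the quotient of $\operatorname{Alb}(\Sigma_\beta)$ by the image of $\operatorname{Alb}(R_\beta)$. Let $a:\Sigma_\beta\to A$ be the induced map with $a(R_\beta)=0$. Then $\eta_R=a^*\omega$ for an invariant form $\omega$. The image $Y=a(\Sigma_\beta)$ has some dimension $n\ge1$.

Let $\lambda$ be the formal primitive of $\omega$ vanishing at $0$, and let $\mathfrak n$ be the ideal of $0$. Since $Y$ is irreducible and $\omega|_Y\ne0$, the series $\lambda$ is non-zero on every branch of $Y$ at $0$. So $\widehat{\mathcal O}_{Y,0}/((\lambda)+\mathfrak n^\ell)$ has length $O(\ell^{n-1})$.

Fix affine coordinates near $0$. Polynomials of degree at most $m$ span a space of functions on $Y$ of dimension at least $c_1m^n$. Fix $r$, and take $\ell=rm$ with $m$ large. Then some polynomial $s$ of degree at most $m$ is non-zero on $Y$ and lies in $(\lambda)+\mathfrak n^\ell$ there.

This relation involves only a finite jet of $\lambda$, so it spreads out over all but finitely many points of $B'$. Since $\Phi=\lambda\circ a$, (5) shows that $s(a(x'))$ vanishes to order at least $\ell$ at almost all places of $S$. It is non-zero, because $x'$ is generic. Thus
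$$rm\,|S|\le\mathbf h\big(s(a(x'))\big)\le c_2m,$$
with $c_2$ independent of $r$ and $m$. Hence $|S|=0$. ∎

## 5. Simple monodromy groups

Let $\mathcal X\to B$ be a smooth model, and let $x\in X(\mathbf M)$ be generic over $\bar K$. Let $V$ be a desingularisation of the closure of $x$ in $X_{\mathbf k}$.

Spreading out gives a smooth irreducible variety $T$, smooth over $B$, with $K\subset\mathbb C(T)\subset\mathbf k$. It also gives a smooth projective family $\mathcal V\to T$ with geometric generic fibre $V$, and a dominant $B$-morphism $\mathcal V\to\mathcal X$. We may assume that each fibre $V_\tau$ maps birationally onto its image.

**Proposition 5.1.** *Let $\tau\in T(\mathbb C)$ lie over $b$. Let $G$ be a simple adjoint group, and let $\rho:\pi_1(X_b)\to G(\mathbb C)$ have Zariski dense image. Then $\rho(\pi_1V_\tau)$ is finite.*

We need the following version of the construction in [Zu, Ey] and [Br, §5].

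**Lemma 5.2.** *Let $X_0$ be a smooth complex projective variety, $L$ a $p$-adic field, and $G$ a split simple adjoint group. Let $\rho:\pi_1(X_0)\to G(L)$ be Zariski dense and unbounded. Then there are:*

* *a spectral cover $\Sigma\to X_0$ with rational periods;*
* *a connected finite étale cover $\Sigma'\to\Sigma$;*
* *a fibration $f:\Sigma'\to Y$, with $Y$ of general type and maximal Albanese dimension,*

*such that $\rho$ is trivial on the fundamental group of a general fibre of $f$.*

*Proof.* By [GS, Theorems 7.1 and 7.3], there is a Lipschitz equivariant pluriharmonic map $u$ from the universal cover of $X_0$ to the Bruhat–Tits building of $G$. Over a dense Zariski open set $X_0^\circ$, it locally takes values in an apartment [Ey, Proposition 1.3.3].

Normalise the valuation so that the affine roots have the form $\alpha+n$ with $n\in\mathbb Z$. Changes of apartment preserve affine roots. So their composites with $u$ form a locally constant sheaf $\mathcal F$ of sets of pluriharmonic functions on $X_0^\circ$, and $\mathcal F/\mathbb Z$ is finite.

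The holomorphic forms $2\partial\phi$, for $\phi\in\mathcal F$, form a finite locally constant sheaf. Let $\Gamma$ be its monodromy group. Let $\Sigma$ be an equivariant projective resolution of the corresponding ramified cover of $X_0$. The forms become distinct sections $\theta_1,\dots,\theta_m$ of $\pi^*\Omega_{X_0}$, permuted faithfully by $\Gamma$. They are holomorphic everywhere, because they are bounded.

For $g\ne1$, choose $j$ with $g^*\theta_j\ne\theta_j$, and put $\eta_g=g^*\theta_j-\theta_j$. This section vanishes at the fixed points of $g$.

Locally $\operatorname{Re}\theta_j=d\phi$ with $\phi\in\mathcal F$. If $c$ is a period of $\operatorname{Re}\theta_j$, analytic continuation gives $\phi+nc\in\mathcal F$ for every integer $n$. As $\mathcal F/\mathbb Z$ is finite, $c$ is rational.

By Selberg's lemma, pass to a finite étale cover of $\Sigma$ on which $\rho$ has torsion-free image. By [Ka, Theorem 13], the Stein factorisation of its Albanese map has a finite étale cover $A\times Y$. Here $A$ is abelian, and $Y$ is of general type and finite over an abelian variety. Pulling back gives a fibration $\Sigma'\to A\times Y$. Let $f$ be its second component.

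The group $\Lambda=\rho(\pi_1\Sigma')$ has finite index in the image of $\rho$, so it is Zariski dense and unbounded. The $\theta_j$ vanish on a general fibre of $\Sigma'\to A\times Y$. So $u$ is constant on the universal cover of this fibre, and its monodromy group $\Lambda_0$ is a bounded normal subgroup of $\Lambda$.

If $\Lambda_0\neq1$, then $\Lambda_0$ is Zariski dense. By Burnside's theorem, its $\mathcal O_L$-span in $\operatorname{End}(\mathfrak g)$ is a lattice. This lattice is stable under conjugation by $\Lambda$, contradicting unboundedness. Thus $\Lambda_0=1$.

A general fibre of $f$ is fibred over $A$, and its representation now factors through the fundamental group of an open subset of $A$. Loops around boundary divisors have images of finite order, hence trivial images. So the representation factors through $\pi_1(A)$. Its image is an abelian normal subgroup of $\Lambda$, and is therefore trivial. ∎

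*Proof of Proposition 5.1.* The assertion is unchanged when we move $\tau$ along a path and transport $\rho$. So we may shrink $T$ and $B$, and replace $K$ by its algebraic closure in $\mathbb C(T)$. We may then assume that $B$ is affine, that all $T_b$ are irreducible, and that all maps $\mathcal V_b\to X_b$ are dominant.

Take $G$ split over $\mathbb Q$. Replace $\rho$ by a $\bar{\mathbb Q}$-generic point of an irreducible component of $\operatorname{Hom}(\pi_1X_b,G)$ through it. This can only decrease the kernel. The new representation has infinite image and acts irreducibly on $\mathfrak g$, so it is still Zariski dense.

**Case 1: some trace of $\operatorname{Ad}\rho$ is not an algebraic integer.** Embed a finitely generated field of definition of $\rho$ in a $p$-adic field, so that this trace has absolute value greater than $1$. Then $\rho$ is unbounded.

Suppose that $\rho(\pi_1V_\tau)$ is infinite. The same holds throughout a ball around $\tau$, whose image $\Delta\subset B$ is open. For each $b'\in\Delta$, apply Lemma 5.2 to $X_{b'}$. Choose a component $\mathcal V'$ of $\mathcal V_{b'}\times_{X_{b'}}\Sigma'$ dominating $\mathcal V_{b'}$. It also dominates $\Sigma'$. We have
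$$\dim\operatorname{im}(\mathcal V'\to T_{b'}\times Y)>\dim T_{b'}.\tag{6}$$
Indeed, otherwise a generically finite cover of a general $V_{\tau'}$, with $\tau'\in T_{b'}$, would map into a general fibre of $f$. Then $V_{\tau'}$ would have finite monodromy.

The families $\mathcal X$, $T$ and $\mathcal V$ are defined over a countable algebraically closed field. Spread out each set of data $(\Sigma,\Gamma,(\eta_g),\Sigma',f,\mathcal V')$ to a family over a variety $Q\to B$ defined over that field. After shrinking $Q$, every geometric fibre has the same algebraic properties: $\Sigma$ is a spectral cover, $\Sigma'$ is étale over it, $Y$ is of general type and maximal Albanese dimension, and $\mathcal V'$ is a dominating component satisfying (6).

There are only countably many such families. So one of them satisfies the hypothesis of Proposition 4.1. Let $\beta$ be the resulting point. By that proposition and Lemma 2.2, all lifts of $x$ to $\Sigma'_\beta$ are $\mathbf M$-points.

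Let $\tau_0\in T(\mathbf k)$ be the tautological point. Then $(\tau_0,x)$ is a generic point of $\mathcal V_{\bar K}$, so it lifts to a generic point $(\tau_0,x'')$ of $\mathcal V'_\beta$. By Corollary 3.3, $f(x'')$ is defined over $\mathbf k$. It is also algebraic over $\bar K(\tau_0,x)$.

Since $x$ is generic in $V$ over $\mathbf k$, the fields $\mathbf k$ and $\bar K(\tau_0,x)$ are algebraically independent over $\bar K(\tau_0)$. So $f(x'')$ is algebraic over $\bar K(\tau_0)$. This contradicts (6).

**Case 2: all traces are algebraic integers.** The traces are then constant on the chosen component. Its members that act irreducibly on $\mathfrak g$ are conjugate to $\rho$ in $\operatorname{GL}(\mathfrak g)$, by elements normalising $G$. As $\operatorname{Out}(G)$ is finite, they form finitely many $G$-orbits. So $\rho$ is rigid, meaning that its orbit is open. After conjugation, it takes values in $G(L)$ for a number field $L$.

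We have an exact sequence
$$1\to\pi_1X_b\to\pi_1\mathcal X\to\pi_1B\to1,$$
and $\pi_1B$ permutes the finitely many open orbits. After a finite étale base change, it fixes the orbit of $\rho$. Since $\rho$ has trivial centraliser, it then extends uniquely to a homomorphism $\pi_1\mathcal X\to G(L)$.

For every $\sigma:L\to\mathbb C$, this extension is Zariski dense and rigid. By Mochizuki's extension of Simpson's theorem [Mo, Lemma 10.13], it underlies a polarised complex variation of Hodge structure.

By Burnside's theorem and the integrality of the traces, the $\mathcal O_L$-span of $\operatorname{Ad}\rho(\pi_1X_b)$ is a lattice in $\operatorname{End}(\mathfrak g_L)$. It is stable under conjugation by $\pi_1\mathcal X$. Thus the variation $\bigoplus_\sigma\operatorname{End}(\mathfrak g)^\sigma$ preserves a lattice. Add its complex conjugate to obtain a real variation, and let $\mathcal L=\bigotimes_p\det F^p$ be its Griffiths line bundle. We use three standard facts.

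* The Chern form of $\mathcal L$ is semipositive, and it is positive on tangent vectors not killed by the period map [Gr, §7].
* Since the monodromy is discrete, $\mathcal L$ is semiample on every fibre $X_b$ [Gr, Theorem 9.7]. Hence it is semiample on $X$.
* The Arakelov inequality [Pe] holds: on a curve mapping to $\mathcal X$, the degree of the canonical extension of $\mathcal L$ is at most a fixed constant times the sum of the genus and the number of punctures. This extension is a $\mathbb Q$-line bundle on a normal crossing compactification of $\mathcal X$, and it commutes with pull-back to curves.

The last fact gives $h_{\mathcal L}(x_i)\le c(1+d(K(x_i)))=o(N_i)$. So the morphism defined by a base-point-free multiple of $\mathcal L|_X$ sends $x$ to a $\mathbf k$-point. It is therefore constant on $V$.

Consequently $\mathcal L$ is numerically trivial on $V_\tau$, and the period map is constant on the universal cover of $V_\tau$. The monodromy of $V_\tau$ is discrete and relatively compact, hence finite. Since $G$ acts faithfully on $\operatorname{End}(\mathfrak g)$, the proposition follows. ∎

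## 6. Proof of Theorem A

We need two lemmas of a known kind; compare Kollár's work on Shafarevich maps and [CCE].

A local system on a fibre $X_{b_0}$ of a model extends to $\mathcal X_\Delta$ for a small disc $\Delta$ around $b_0$, since $\mathcal X_\Delta$ retracts onto that fibre.

**Lemma 6.1.** *The union of all irreducible curves in fibres of $\mathcal X_\Delta$ whose normalisations have finite monodromy is a countable union of closed analytic subsets $E_n$. If the local system is big (respectively large) on $X_{b_0}$, it is so on $X_b$ for all but countably many $b\in\Delta$.*

*Proof.* For each genus and positive degree, the space of stable maps to fibres is proper over $\Delta$. The monodromy group is locally constant on the locus of maps with smooth source. Take the closures of those components of this locus on which the monodromy is finite.

The fundamental group of a smooth curve surjects onto that of a nodal degeneration. So all members of these closures have finite monodromy. Let the $E_n$ be the sets they sweep out. These are closed analytic, by properness.

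In the big case, each $E_n$ is a proper subset of the irreducible space $\mathcal X_\Delta$, so it contains only countably many fibres. In the large case, each $E_n$ misses $X_{b_0}$, so its image in $\Delta$ is discrete. ∎

**Lemma 6.2.** *A smooth complex projective variety $Y$ with a big local system of virtually solvable monodromy has a finite étale cover of maximal Albanese dimension.*

*Proof.* After a finite étale cover, the algebraic monodromy group $H$ is connected and solvable. We may also assume that the monodromy has torsion-free image in the torus $H/H_u$, where $H_u$ is the unipotent radical.

Let $Y_0$ be a very general fibre of the Stein factorisation of the Albanese map. The restriction $H^1(Y,\mathbb C)\to H^1(Y_0,\mathbb C)$ is zero. So the algebraic monodromy group $N$ of $Y_0$ lies in $H_u$. It is normal in $H$.

The space $\operatorname{Hom}(N,\mathbb G_a)$ embeds in $H^1(Y_0,\mathbb C)$. The monodromy of the fibration acts on this subspace through a Zariski dense subgroup of the connected solvable group $H$. On the other hand, its algebraic monodromy group has semisimple identity component [De, 4.2.9]. So it acts trivially.

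By the invariant cycle theorem [De, 4.1.1], these classes come from $H^1(Y,\mathbb C)$. They are therefore zero, and $N=1$. By bigness, $Y_0$ is a point. ∎

*Proof of Theorem A.* By Lemma 6.1 and resolution of singularities, we may assume that the model is smooth and that $X_{b_0}$ carries a big local system.

Suppose the theorem is false. Then for each $n$, the set of points with $h(x)>n(1+d(K(x)))$ is Zariski dense. Choose a countable dense subset of each of these sets, and let $(x_i)_{i\in I}$ be their union. The sets
$$\{i: x_i\notin Z,\ h(x_i)>n(1+d(K(x_i)))\},$$
for $n\ge1$ and closed $Z\subsetneq X_{\bar K}$, have the finite intersection property. Choose an ultrafilter containing them, and put $N_i=h(x_i)$. Then
$$x=(x_i)\in X(\mathbf M)\text{ is generic over }\bar K,\qquad x\notin X(\mathbf k).\tag{7}$$

Some finite étale cover of $X_{b_0}$ makes the algebraic monodromy group connected. This cover extends to the family after an étale base change near $b_0$. By Lemma 2.2, property (7) passes to the cover. So we may assume that the algebraic monodromy group is connected.

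Let $V$ and $\mathcal V\to T$ be as in §5. By (7), $\dim V>0$. Since $\mathcal V$ covers $\mathcal X$, the variety $V$ is of general type. By Lemma 6.1, we can choose $\tau$ over a point near $b_0$ such that the local system is big on $V_\tau$.

By Proposition 5.1, $\pi_1V_\tau$ has finite image in every simple adjoint quotient of the algebraic monodromy group. Its monodromy is therefore virtually solvable. By Lemma 6.2, $V_\tau$ has a finite étale cover of maximal Albanese dimension.

This cover extends over an étale neighbourhood of $\tau$, and the Albanese dimension is constant in smooth projective families. So $V$ has a connected finite étale cover $V'$ over $\mathbf k$ of maximal Albanese dimension.

By Lemma 2.2, $V'$ has an $\mathbf M$-point that is generic over $\mathbf k$. Proposition 3.2 gives $\kappa(V')=0$. But $V'$ is of general type and of positive dimension, a contradiction. ∎

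## 7. Proof of Theorem B

The passage from bounded height to constant models is classical (Noguchi, Maehara). We include a proof.

**Lemma 7.1.** *Let $Z$ be a geometrically integral projective $K$-variety of general type. Suppose that a set of $K$-points of bounded height is Zariski dense in $Z$. Then $Z$ has a constant model inducing all these points outside some proper closed subset.*

*Proof.* Take $B$ projective, and put $n=\dim Z$. Let $f:\mathcal Z\to B$ be a model of a desingularisation of $Z$, with smooth total space. Choose $m$ such that the $m$-canonical map of $Z$ is birational. The bundle $\mathcal E=f_*\omega_{\mathcal Z/B}^{\otimes m}$ is nef [Vi].

Sections of bounded height form finitely many irreducible families. The non-dominating families lie in a proper closed subset of $Z$. A dominating family gives a dominant rational map $P\times B\dashrightarrow\mathcal Z$ over $B$, with $P$ smooth and projective. Pull-back of forms gives an injection
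$$\mathcal E\hookrightarrow H^0\big(P,(\Omega_P^n)^{\otimes m}\big)\otimes\mathcal O_B .$$

A subsheaf of non-negative degree of a trivial bundle is a constant subbundle. So $\mathcal E$ is trivial, and the composite $P_K\dashrightarrow Z\dashrightarrow\mathbb P(H^0(\mathcal E))_K$ is defined over $\mathbb C$.

The $m$-canonical image of $Z$ is thus a constant model. It does not depend on $P$, and it induces the general members of the family. The remaining members form families of smaller dimension, and we conclude by induction. ∎

Theorem A gives (H). Together with Lemma 7.1, it gives (G).

Now suppose that some fibre carries a large local system. By Lemma 6.1, uncountably many fibres do. A very general one is isomorphic to $X_{\bar K}$ through a field isomorphism $\bar K\simeq\mathbb C$. In particular, $X_{\bar K}$ contains no rational curve. By [Br, Theorem A], every subvariety of $X_{\bar K}$ not contained in $\operatorname{Sp}(X)$ is of general type.

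After a finite extension of $K$, each such subvariety satisfies the hypotheses of Theorem A, because largeness passes to subvarieties. Noetherian induction gives (1) with $Z=\operatorname{Sp}(X)$.

Consider the irreducible components of the closure of $(X\setminus\operatorname{Sp}X)(K)$. They have dense sets of $K$-points, so they are geometrically integral, and Lemma 7.1 applies to them. The points not yet induced have a closure containing none of these components. Repeating the argument gives the first assertion of (S).

Finally, let $T_K\dashrightarrow Z$ be one of these constant models, with $T$ smooth. Let $Z'$ be the normalisation of $Z$. As $Z'_{\bar K}$ has no rational curves, $T_K\to Z'$ is a morphism. Spread it out, and choose a general $b\in B$.

The numerical class on $T$ pulled back from an ample class does not depend on $b$. So the birational morphisms $T_K\to Z'$ and $T_K\to(Z'_b)_K$ contract the same curves. Both targets are normal, hence $Z'\simeq(Z'_b)_K$ compatibly with these morphisms. This proves the last assertion of (S). ∎

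## References

[BP] D. Bertrand, A. Pillay, *A Lindemann–Weierstrass theorem for semi-abelian varieties over function fields*, J. Amer. Math. Soc. 23 (2010).

[Br] Y. Brunebarbe, *Hyperbolicity in presence of a large local system*, arXiv, 2022.

[Bu] A. Buium, *Intersections in jet spaces and a conjecture of S. Lang*, Ann. of Math. 136 (1992).

[CCE] F. Campana, B. Claudon, P. Eyssidieux, *Représentations linéaires des groupes kählériens: factorisations et conjecture de Shafarevich linéaire*, Compos. Math. 151 (2015).

[Ch] C.-L. Chai, *A note on Manin's theorem of the kernel*, Amer. J. Math. 113 (1991).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[Ey] P. Eyssidieux, *Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe*, Invent. Math. 156 (2004).

[Ga1] G. Gao, *A counting argument for the geometric Bombieri–Lang conjecture on ramified covers of abelian varieties*, arXiv:2511.17010.

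[Ga2] G. Gao, *GCD and ABC inequalities for abelian varieties over function fields*, arXiv:2610.20379.

[Gr] P. Griffiths, *Periods of integrals on algebraic manifolds III*, Publ. Math. IHÉS 38 (1970).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[Ka] Y. Kawamata, *Characterization of abelian varieties*, Compos. Math. 43 (1981).

[MM] B. Mazur, W. Messing, *Universal extensions and one dimensional crystalline cohomology*, Lecture Notes in Math. 370.

[Mo] T. Mochizuki, *Kobayashi–Hitchin correspondence for tame harmonic bundles and an application*, Astérisque 309 (2006).

[Pe] C. Peters, *Arakelov-type inequalities for Hodge bundles*, arXiv:math/0007102.

[PZ] A. Pillay, M. Ziegler, *Jet spaces of varieties over differential and difference fields*, Selecta Math. 9 (2003).

[Si] J. Silverman, *Heights and the specialization map for families of abelian varieties*, J. reine angew. Math. 342 (1983).

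[Tu] G. Turcas, *On Serre's uniformity question and the Bombieri–Lang conjecture*, arXiv:2612.13015.

[Vi] E. Viehweg, *Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces*, Adv. Stud. Pure Math. 1 (1983).

[Xi] J. Xie, *Recent progress on the geometric Bombieri–Lang conjecture*, arXiv:2607.02165.

[XY1] J. Xie, X. Yuan, *Partial heights, entire curves, and the geometric Bombieri–Lang conjecture*, arXiv:2305.14789.

[XY2] J. Xie, X. Yuan, *The geometric Bombieri–Lang conjecture for ramified covers of abelian varieties*, arXiv:2308.08117.

[Ya1] K. Yamanoi, *Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties*, Forum Math. 16 (2004).

[Ya2] K. Yamanoi, *On fundamental groups of algebraic varieties and value distribution theory*, Ann. Inst. Fourier 60 (2010).

[Ya3] K. Yamanoi, *Holomorphic curves in algebraic varieties of maximal Albanese dimension*, Internat. J. Math. 26 (2015).

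[Zu] K. Zuo, *Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of π₁ of compact Kähler manifolds*, J. reine angew. Math. 472 (1996).
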